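\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mR}{\mathcal R}
\newcommand{\mF}{\mathcal F}
\newcommand{\mV}{\mathcal V}
\newcommand{\mX}{\mathcal X}
\newcommand{\mC}{\mathcal C}
\newcommand{\mA}{\mathcal A}
\newcommand{\mG}{\mathcal G}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\tV}{\widetilde V}
\newcommand{\tchi}{\widetilde\chi}

\begin{document}

\begin{abstract}
We study the wave operators of $H=(-\Delta)^m+V$ on $\R^n$ for $m\geq1$ and $n>2m$. We show that they are bounded on $L^p(\R^n)$ for all $1\leq p\leq\infty$ whenever zero energy is regular and $V$ belongs to a certain space that is invariant under translations and under the scaling of $H$. The potential may be large, and $H$ may have embedded eigenvalues. In particular, it suffices that $|V(x)|\les\la x\ra^{-2m-}$ when $n\leq4m-1$, and that $\la x\ra^{\frac12+}V\in H^{\frac{n+1}2-2m}$ when $n\geq4m-1$. Both decay exponents are sharp, and so is the order of smoothness when $n>4m-1$.
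\end{abstract}

\title[Wave operators with scaling-critical potentials]{$L^p$-continuity of wave operators for classical and higher order Schr\"odinger operators with scaling-critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper concerns the equation
$$
i\psi_t=(-\Delta)^m\psi+V\psi,\qquad x\in\R^n,\qquad m\in\mathbb N,\quad n>2m,
$$
with a real-valued potential $V$. The classical case $m=1$ is included. Put $H_0=(-\Delta)^m$ and $H=H_0+V$. We ask how little decay and smoothness of $V$ is needed for the wave operators
$$
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}
$$
to be bounded on every $L^p(\R^n)$.

Throughout, $\la x\ra=(1+|x|^2)^{1/2}$, $D=-i\nabla$, and $\mF f(\xi)=\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The notation $A\les B$ means $A\leq CB$, a prime denotes the conjugate exponent, and $H^s$ is the $L^2$-based Sobolev space. We set
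$$
s=\frac{n+1}2-2m,\qquad \nu=\frac{n-1}{2m-1},\qquad \nu'=\frac{n-1}{n-2m}.
$$
A \emph{unit atom} is a function $a$ supported in the closed unit ball such that
\begin{enumerate}[i)]
\item $\|a\|_{\nu}\leq1$, when $2m<n\leq4m-1$,
\item $\|a\|_{H^s}\leq1$ or $\|\widehat a\|_{\nu'}\leq1$, when $n>4m-1$.
\end{enumerate}
An \emph{atom} is a function $R^{-2m}a((x-x_0)/R)$ with $a$ a unit atom, $R>0$ and $x_0\in\R^n$. Let $\mV$ be the space of sums $V=\sum c_ja_j$ of atoms with $\sum|c_j|<\infty$, normed by the infimum of $\sum|c_j|$. This norm is invariant under translations and under $V\mapsto\lambda^{2m}V(\lambda\,\cdot)$, and $C_c^\infty$ is dense in $\mV$. The H\"older, Sobolev and Hausdorff--Young inequalities give $\mV\subset L^{n/2m}$. Hence $H$ is self-adjoint with form domain $H^m$.

We begin with small potentials.

\begin{theorem}\label{thm:small}
Let $n>2m\geq2$. There is $c>0$ such that, for real-valued $V$ with $\|V\|_{\mV}\leq c$, the wave operators exist and $\|W_\pm-I\|_{L^p\to L^p}\les\|V\|_{\mV}$ for all $1\leq p\leq\infty$.
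\end{theorem}

Zero energy is called regular if $Hu=0$ has no nonzero solution $u\in\dot H^m$. For the rapidly decaying potentials of \cite{EG}, such a solution decays like $|x|^{2m-n}$, so regularity in the sense of \cite{EG} implies regularity in this sense. Our main result needs no other spectral hypothesis.

\begin{theorem}\label{thm:main}
Let $n>2m\geq2$, let $V\in\mV$ be real-valued, and assume that zero energy is regular. Then $W_\pm$ exist, are complete, and extend to bounded operators on $L^p(\R^n)$ for all $1\leq p\leq\infty$.
\end{theorem}

\begin{corollary}\label{cor:main}
The conclusion of Theorem~\ref{thm:main} holds if $V$ is real-valued, zero energy is regular, and one of the following is satisfied.
\begin{enumerate}[i)]
\item $2m<n\leq4m-1$, and for some $\nu\leq r\leq\infty$
$$
\sum_{j\in\mathbb Z}2^{j(2m-\frac nr)}\|V\|_{L^r(2^j\leq|x|<2^{j+1})}<\infty.
$$
This holds if $|V(x)|\les\la x\ra^{-\beta}$ for some $\beta>2m$.
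\item $n\geq4m-1$, and $\la x\ra^\sigma V\in H^s$ for some $\sigma>\frac12$. This holds if $\la x\ra^\beta V\in C^\alpha$ for some $\beta>\frac{n+1}2$ and $\alpha>s$.
\item $n>4m-1$, and $\mF(\la x\ra^\sigma V)\in L^r$ for some $1\leq r\leq\nu'$ and $\sigma>2m-\frac n{r'}$.
\end{enumerate}
\end{corollary}

Indeed, in each case a dyadic decomposition in $|x|$ writes $V$ as a summable series of multiples of atoms. The piece $V_j$ at $|x|\approx2^j$ has coefficient at most a constant times $2^{j(2m-n/r)}\|V_j\|_r$, $2^{j/2}\|V_j\|_{\dot H^s}$ or $2^{j(2m-n/r')}\|\widehat{V_j}\|_r$, respectively.

The next result shows that the decay rates cannot be lowered.

\begin{theorem}\label{thm:sharp}
For each of the following real-valued potentials, zero energy is regular and $W_\pm$ are unitary on $L^2$, but $W_\pm$ are not bounded on both $L^1$ and $L^\infty$.
\begin{enumerate}[i)]
\item For $n>2m$: the potential $V(x)=-c\la x\ra^{-2m}/\log(2+|x|^2)$ with $c>0$ small.
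\item For $n>4m-1$ and any $2m<\beta<\frac{n+1}2$: a suitable smooth radial potential with $|\partial^\alpha V(x)|\les_\alpha\la x\ra^{-\beta}$ for all $\alpha$.
\end{enumerate}
\end{theorem}

The first example also shows that $\ell^1$ cannot be replaced by $\ell^r$, $r>1$, in the definition of $\mV$. The order of smoothness is sharp by a result of Erdo\u gan, Goldberg and Green \cite{EGG1}: for $n>4m-1$ and $0\leq\alpha<s$ there is a compactly supported $V\in C^\alpha$ whose wave operators are unbounded on $L^\infty$. We do not prove that the local exponent $\nu$ is optimal.

By the identity $f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*$, every $L^p\to L^q$ bound for $f(H_0)$ passes to $f(H)P_{ac}(H)$. For example, under the hypotheses of Theorem~\ref{thm:main},
\begin{equation}\label{eq:disp}
\|e^{-itH}P_{ac}(H)\|_{L^1\to L^\infty}\les|t|^{-\frac n{2m}}.
\end{equation}

The closest earlier results are those of Erdo\u gan and Green \cite{EG,EG2}, which extend Yajima's theorems \cite{Yaj1,Yaj3} from $m=1$ to $m>1$. For large potentials they obtain the range $1\leq p\leq\infty$ when zero is regular and three further conditions hold. First, $|V(x)|\les\la x\ra^{-\beta}$ with $\beta>n+5$ for odd $n$ and $\beta>n+4$ for even $n$. Second, $V$ has some positive Sobolev regularity when $n=4m-1$, and satisfies a Fourier--Lebesgue condition when $n>4m-1$. In the Sobolev scale the latter amounts to more than $\frac n{n-2m}s$ derivatives. Third, $H$ has no positive eigenvalues. Theorem~\ref{thm:main} lowers the decay and the Sobolev regularity to their critical values and removes the third condition. Part iii) of Corollary~\ref{cor:main} covers the Fourier--Lebesgue condition, with half the weight.\footnote{The proof in \cite{EG} uses an exponent slightly below $\nu'$, and this is the condition we mean. The exponent printed in the statements there is slightly above $\nu'$, and we make no claim for it.} This settles two questions raised in \cite{EG}: no smoothness is needed when $n=4m-1$, and embedded eigenvalues do not affect $L^p$ boundedness. Such eigenvalues can occur for $m>1$ even when $V\in C_c^\infty$, see \cite{FSWY}.

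For $m=1$ and $n=3$, Beceanu \cite{Bec} stated a structure formula, which implies the $L^p$ bounds, for the class in Corollary~\ref{cor:main}~i) with $r=2$. Beceanu and Schlag later proved the formula when $\la x\ra^\sigma V\in L^2$ with $\sigma>1$ \cite{BS}, and for small potentials in a different scale-invariant norm \cite{BS2}. In \cite{BS2} they describe its validity in the critical class as unclear. We obtain the $L^p$ bounds in that class, though not that formula. The estimate \eqref{eq:disp} was known for scaling-critical potentials when $n<4m$ \cite{BG,EGG2}, and with $s$ derivatives and faster decay in odd dimensions \cite{EG0,CHHZ}. The assumption at zero energy cannot be dropped; see \cite{EGL,CSWY1,CSWY2} for the effect of threshold obstructions, and \cite{CMY} for recent endpoint results when $m=1$.

The first Born term is a superposition of operators $\phi B$, where $\phi$ is the indicator function of a half-space and $B$ commutes with $H_0$. This formula is due to Yajima \cite{Yaj1} for $m=1$, see also \cite{Bec,BS}, and to \cite{EG} for $m>1$. The new point is how we iterate it. Since $B$ commutes with $H_0$, it factors out of the next time integral. Every Born term is then a superposition of \emph{first} Born terms of the truncated potentials $V\phi$. Truncation destroys smoothness in one direction, but derivatives in the other $n-1$ directions suffice to control the first Born term. For large potentials we reduce to a finite rank problem and apply Wiener's lemma, in the spirit of \cite{Bec,BG}.

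Section~\ref{sec:Born} treats the Born series and proves Theorem~\ref{thm:small}. Section~\ref{sec:low} treats bounded energies, including zero and embedded eigenvalues. Section~\ref{sec:high} treats high energies and completes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}, and two technical lemmas in Section~\ref{sec:tech}. Since $W_-g=\overline{W_+\overline g}$, we only consider $W_+$.

\section{Born Series}\label{sec:Born}

Fix a smooth even cut-off $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\tchi=1-\chi$. Fix $\varphi\in C_c^\infty(\frac12,2)$ with $\sum_\lambda\varphi(r/\lambda)=1$ for $r>0$. Sums over $\lambda$ and $\mu$ run over powers of $2$. With $p_0=\frac{2n}{n+2m}$ we have $H^m\subset L^{p_0'}$ and $L^{p_0}\subset H^{-m}$, and multiplication by $V\in L^{n/2m}$ maps $L^{p_0'}$ to $L^{p_0}$.

A bounded operator $T$ on $L^2$ is \emph{admissible} if
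$$
\|T\|_*:=\max\big(\|T\|_{L^1\to L^1},\|T\|_{L^\infty\to L^\infty}\big)<\infty,
$$
the norms being computed on $L^2\cap L^1$ and $L^2\cap L^\infty$. Then $\|T^*\|_*=\|T\|_*$, and $T$ extends to every $L^p$. Let $\mC$ be the Banach algebra of admissible operators that commute with the group $e^{itH_0}$. It contains composition with any isometry of $\R^n$, and $\beta(D)$ for any $\beta\in\mF L^1$.

We use Friedrichs' operation $\Gamma$, see \cite{Fr}. For bounded $A:H^{2m}\to H^{-2m}$, write $Z=\Gamma(A)$ if $Z$ is bounded on $L^2$ and
\begin{equation}\label{eq:Gamma}
H_0Z-ZH_0=-A\ \text{ on }H^{2m},\qquad Ze^{-itH_0}\to0\ \text{ strongly as }t\to+\infty.
\end{equation}
Differentiating $e^{itH_0}Ze^{-itH_0}g$ shows that there is at most one such $Z$, and that
\begin{equation}\label{eq:Abel}
\Gamma(A)g=\lim_{\epsilon\to0^+}i\int_0^\infty e^{-\epsilon t}e^{itH_0}Ae^{-itH_0}g\,dt,\qquad g\in H^{2m}.
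\end{equation}
It follows from \eqref{eq:Gamma} that
\begin{equation}\label{eq:module}
\Gamma(AB)=\Gamma(A)B,\qquad\Gamma(BA)=B\,\Gamma(A),\qquad B\in\mC.
\end{equation}

\begin{lemma}\label{lem:ident}
Let $V\in\mV$ be real-valued and $\eta(D)\in\mC$. If $Z$ is admissible and $Z=\eta(D)+\Gamma(VZ)$, then $e^{itH}e^{-itH_0}\eta(D)\to Z$ strongly as $t\to+\infty$.
\end{lemma}

\begin{proof}
For $g\in H^{2m}$ we have $Zg\in L^2\cap L^{p_0'}$, so $H_0Zg=ZH_0g-VZg\in H^{-m}$. Hence $Zg\in H^m$ and $HZg=ZH_0g$. Therefore $Z=e^{itH}Ze^{-itH_0}$, and the claim follows from the second condition in \eqref{eq:Gamma}.
\end{proof}

The Born series thus reads $W_+=I+\Gamma(V)+\Gamma(V\Gamma(V))+\cdots$. To describe its first term, let $h=(\tau,\omega)\in\R\times S^{n-1}$ and put
$$
\phi_h=\mathbf 1_{\{x\cdot\omega<\tau\}},\qquad\sigma_hx=x+2(\tau-x\cdot\omega)\omega,\qquad S_hg=g\circ\sigma_h.
$$
Here $\sigma_h$ is the reflection in the hyperplane $x\cdot\omega=\tau$. As in \cite{EG}, let
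$$
p_\omega(\xi)=\Big(\sum_{\ell=0}^{m-1}|\xi+\omega|^{2\ell}|\xi|^{2m-2-2\ell}\Big)^{-1}.
$$
Then $p_\omega\approx\la\xi\ra^{2-2m}$ and $|\partial^\alpha p_\omega|\les\la\xi\ra^{2-2m-|\alpha|}$. If $m=1$ then $p_\omega=1$. If $m>1$ then $p_\omega$ is a symbol of negative order, so it lies in $\mF L^1$. In both cases
\begin{equation}\label{eq:pomega}
\|\partial_r^j\,p_\omega(D/r)\|_*\les_jr^{-j}.
\end{equation}

\begin{lemma}\label{lem:formula}
For $f\in C_c^\infty$, $\Gamma(f)$ exists, $\Gamma(f)^*=-\Gamma(\overline f)$, and with $c_n=i(2\pi)^{-n}$
\begin{equation}\label{eq:refl}
\Gamma(f)=\int\phi_hS_hM_h\,dh,\qquad M_h=c_n\int_0^\infty e^{ir\tau}r^{n-2m}\widehat f(r\omega)\,p_\omega(D/r)\,dr.
\end{equation}
Moreover $\int\|M_h\|_*\,dh<\infty$.
\end{lemma}

\begin{proof}
Let $\widehat g\in C_c^\infty(\R^n\setminus\{0\})$. Then $\|fe^{-itH_0}g\|_2$ decays rapidly, so the limit in \eqref{eq:Abel} exists for $A=f$. It equals
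\begin{equation}\label{eq:kint}
-\lim_{\epsilon\to0^+}(2\pi)^{-n}\int\widehat f(k)e^{ik\cdot x}\big(|D+k|^{2m}-|D|^{2m}+i\epsilon\big)^{-1}g\,dk.
\end{equation}
For $k=r\omega$ and $p=p_\omega(\xi/r)$ we have $|\xi+k|^{2m}-|\xi|^{2m}=r^{2m-1}(2\omega\cdot\xi+r)/p$, and hence
$$
\frac{-1}{|\xi+k|^{2m}-|\xi|^{2m}+i\epsilon}=\frac{ip}{r^{2m-1}}\int_0^\infty e^{it(2\omega\cdot\xi+r)}e^{-\epsilon tp/r^{2m-1}}\,dt.
$$
The functions $(p_\omega e^{-ap_\omega})(D/r)g$ are bounded in the Schwartz space uniformly in $a\geq0$, $r$ and $\omega$. By dominated convergence, \eqref{eq:kint} equals
\begin{equation}\label{eq:transl}
c_n\int_{S^{n-1}}\int_0^\infty\!\!\int_0^\infty r^{n-2m}\widehat f(r\omega)e^{ir(x\cdot\omega+t)}\big(p_\omega(D/r)g\big)(x+2t\omega)\,dr\,dt\,d\omega.
\end{equation}
The substitution $\tau=x\cdot\omega+t$ gives \eqref{eq:refl}. By \eqref{eq:pomega} and integration by parts, the part $r\approx\mu$ of $M_h$ has norm $\les_f\mu^{n-2m+1}\la\mu\ra^{-n}\la\mu\tau\ra^{-2}$. So $\int\|M_h\|_*dh<\infty$, and \eqref{eq:refl} defines a bounded operator on $L^2$. The relations \eqref{eq:Gamma} and the formula for the adjoint follow from \eqref{eq:Abel} for $g$ as above, and in general by density.
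\end{proof}

We now define the space in which the series is summed. Let $f^\sharp(\tau,\omega)$ be the Radon transform of a compactly supported distribution $f$, so that $\widehat f(r\omega)=\int e^{-ir\tau}f^\sharp(\tau,\omega)\,d\tau$. Put
$$
q=\frac{2n}{2n-1},\qquad N_f(\omega)=\|\partial_\tau^{n-2m}f^\sharp(\cdot,\omega)\|_{L^q(\R)},\qquad\|f\|_Y=\|N_f\|_{L^q(S^{n-1})}.
$$
Suppose $f$ is supported in the unit ball. Then $f^\sharp$ vanishes for $|\tau|>1$, and by the Hausdorff--Young inequality
$$
|f^\sharp(\tau,\omega)|+|\widehat f(r\omega)|+\|r^{n-2m}\widehat f(r\omega)\|_{L^{q'}_r}\les N_f(\omega).
$$
H\"older's inequality then gives
\begin{equation}\label{eq:FL1}
\int|\widehat f(k)|\,|k|^{-2m}\,dk\les\|f\|_Y.
\end{equation}
Define $X$ in the same way as $\mV$, taking as unit atoms the distributions supported in the closed unit ball with $\|f\|_Y\leq1$. By mollifying and telescoping, every element of $X$ is a sum of multiples of \emph{smooth} atoms, with comparable norm. The left side of \eqref{eq:FL1} is invariant under our translations and dilations. So each $f\in X$ equals $H_0u$ with $\|u\|_\infty\les\|f\|_X$, and multiplication by $f$ is bounded from $H^{2m}$ to $H^{-2m}$.

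Let $\mX$ be the Banach space of operators
$$
A=\sum_jf_jB_j,\qquad f_j\in X,\quad B_j\in\mC,
$$
normed by the infimum of $\sum\|f_j\|_X\|B_j\|_*$. It is a right $\mC$-module, and left multiplication by a translation is an isometry of $\mX$. If $f_\alpha\in X$ is measurable and $B_\alpha\in\mC$ is weakly measurable, then approximating $f_\alpha$ by countably valued functions gives
$$
\Big\|\int f_\alpha B_\alpha\,d\alpha\Big\|_{\mX}\leq\int\|f_\alpha\|_X\|B_\alpha\|_*\,d\alpha.
$$

Let $\mA$ consist of the indicator functions of half-spaces and the plane waves $e^{ik\cdot x}$, $k\in\R^n$. The following two lemmas are proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:cut}
There is $\delta>0$ such that the following hold for all $V\in\mV$.
\begin{enumerate}[i)]
\item $\|V\phi\|_X\les\|V\|_{\mV}$ for $\phi\in\mA$, and $\{V\phi:\phi\in\mA\}$ is relatively compact in $X$.
\item Let $\phi_j$ be finitely many functions, each the difference of two indicator functions of half-spaces. Let $w_j\geq0$ satisfy $\sum w_j\leq1$ and $\sup_x\sum w_j|\phi_j(x)|\leq d\leq1$. Then $\sum w_j\|V\phi_j\|_X\les d^\delta\|V\|_{\mV}$.
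\end{enumerate}
\end{lemma}

Let $\Sigma=[-2,2]\times S^{n-1}$. Integrating first in $\tau$ if $|x|\leq1$, and first in $\omega$ otherwise, and using $n\geq3$, we have
\begin{equation}\label{eq:slab}
|\{h\in\Sigma:|x\cdot\omega-\tau|\leq T\}|\les T/\la x\ra.
\end{equation}

\begin{lemma}\label{lem:square}
For $y\in\R^n$ let $\Psi_y(\xi)=e^{iy\cdot\xi}\varphi(|\xi|)$ and $\mS_yg=(\sum_{\lambda\geq1/16}|\Psi_y(D/\lambda)g|^2)^{1/2}$. There is $C=C(n)$ such that, for $1<p<\infty$,
$$
\sup_x\Big(\int_\Sigma|(\mS_yg)(\sigma_hx)|^p\,dh\Big)^{1/p}\les_p\la y\ra^C\|g\|_\infty.
$$
\end{lemma}

The main estimate of the paper is the following.

\begin{prop}\label{prop:Born}
For $A\in\mX$ and $V\in\mV$, the operator $\Gamma(A)$ exists, and $K_VA:=V\Gamma(A)$ belongs to $\mX$, with
$$
\|\Gamma(A)\|_*\les\|A\|_{\mX},\qquad\|K_VA\|_{\mX}\les\|V\|_{\mV}\|A\|_{\mX}.
$$
Moreover, let $T_j$ be uniformly bounded operators on $\mX$ such that $T_j(AB)=T_j(A)B$ for $B\in\mC$, and $\|T_jf\|_{\mX}\to0$ for each $f\in C_c^\infty$. Then $\|T_jK_V\|_{\mX\to\mX}\to0$.
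\end{prop}

\begin{proof}
By \eqref{eq:module} it suffices to treat $A=f$, uniformly over smooth atoms $f$ of $X$. We show that $\|\Gamma(f)\|_*\les1$, and that for each integer $\ell\geq0$
\begin{equation}\label{eq:claim}
\begin{gathered}
\Gamma(f)=\int\phi_\alpha B_\alpha\,d\alpha+Z_\ell,\qquad\phi_\alpha\in\mA,\quad B_\alpha\in\mC,\\
\int\|B_\alpha\|_*\,d\alpha\leq C_\ell,\qquad\|VZ_\ell\|_{\mX}\les2^{-c\ell}\|V\|_{\mV}\ \text{ for all }V\in\mV,
\end{gathered}
\end{equation}
with $c>0$ and $C_\ell$ independent of $f$. The case $\ell=0$ and Lemma~\ref{lem:cut} give the bound on $K_V$. Also, \eqref{eq:claim} gives
$$
\|T_jK_Vf\|_{\mX}\les C_\ell\sup_{\phi\in\mA}\|T_j(V\phi)\|_{\mX}+2^{-c\ell}\|V\|_{\mV}.
$$
The supremum tends to zero by the compactness in Lemma~\ref{lem:cut}, which proves the last assertion. The claim \eqref{eq:claim} is invariant under translations and dilations, so we may assume that $f$ is supported in the unit ball and $\|f\|_Y\leq1$.

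\smallskip\noindent\emph{Step 1: the absolutely convergent parts.} If $m>1$, insert into \eqref{eq:kint} the partition
$$
1=\chi(r)+\tchi(r)\chi(8|D|/r)+\tchi(r)\tchi(8|D|/r),\qquad r=|k|,
$$
and put $\widetilde p_\omega(\xi)=p_\omega(\xi)\tchi(8|\xi|)$. If $m=1$, use $1=\chi(r)+\tchi(r)$ and put $\widetilde p_\omega=1$. The middle term, present only for $m>1$, contributes
$$
-(2\pi)^{-n}\int\tchi(|k|)\widehat f(k)|k|^{-2m}e^{ik\cdot x}\,b_\omega(D/|k|)\,dk,\qquad b_\omega(\xi)=\frac{\chi(8|\xi|)}{|\xi+\omega|^{2m}-|\xi|^{2m}}.
$$
The functions $b_\omega$ are bounded in $C_c^\infty$. By \eqref{eq:FL1}, this term is an integral of the kind allowed in \eqref{eq:claim}.

The other two terms have the form \eqref{eq:refl}, with $M_h$ replaced by $M_h^{lo}$ and $M_h^{hi}$. These are defined by replacing $p_\omega(D/r)$ with $\chi(r)p_\omega(D/r)$ and $\tchi(r)\widetilde p_\omega(D/r)$, respectively. Note that $\widetilde p_\omega$ also satisfies \eqref{eq:pomega}. Insert $\varphi(r/\mu)$, express $\widehat f$ through $f^\sharp$, and integrate by parts in $r$. The resulting piece of either operator has norm
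$$
\les_NN_f(\omega)\int_{-1}^1\mu^{n-2m+1}\la\mu(\tau-t)\ra^{-N}\,dt.
$$
Summing over $\mu\les1$ and $\mu\gtrsim1$, respectively, we get
$$
\int\|M_h^{lo}\|_*\,dh+\int_{|\tau|>2}\|M_h^{hi}\|_*\,dh\les1.
$$
It remains to study $Z=\int_\Sigma\phi_hS_hM_h^{hi}\,dh$. Up to a constant, $r^{n-2m}\widehat f(r\omega)$ is the Fourier transform in $\tau$ of $\partial_\tau^{n-2m}f^\sharp$. If $m=1$, then $M_h^{hi}$ is a scalar, and its $L^q_\tau$ norm is $\les N_f(\omega)$ by the Mikhlin theorem. This finishes the proof for $m=1$, with $Z_\ell=0$. From now on $m>1$.

\smallskip\noindent\emph{Step 2: a square function bound.} Take $\varphi_1\in C_c^\infty(\frac14,4)$ equal to $1$ on the support of $\varphi$. For $u>0$ write
$$
\varphi_1(|\xi|)\,\widetilde p_\omega(\xi/u)=\int e^{iy\cdot\xi}\kappa(u,\omega,y)\,dy.
$$
Then $\kappa=0$ for $u>32$, and $|(u\partial_u)^j\kappa|\les_{j,N}u^{2m-2}\la y\ra^{-N}$. The symbol of $M_h^{hi}$ vanishes for $|\xi|<\frac18$, so
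\begin{gather*}
M_h^{hi}=\int\sum_{\lambda\geq1/16}L_{\lambda,y}(h)\,\Psi_y(D/\lambda)\,dy,\\
L_{\lambda,y}(h)=c_n\int_0^\infty e^{ir\tau}\tchi(r)\kappa(r/\lambda,\omega,y)\,r^{n-2m}\widehat f(r\omega)\,dr.
\end{gather*}
Since $m>1$, for any choice of signs the function $\mathbf 1_{r>0}\tchi(r)\sum_\lambda\pm\kappa(r/\lambda,\omega,y)$ is a Mikhlin multiplier with constant $\les\la y\ra^{-N}$. By Khinchin's inequality, $G_y=(\sum_\lambda|L_{\lambda,y}|^2)^{1/2}$ satisfies $\|G_y\|_{L^q(\Sigma)}\les_N\la y\ra^{-N}$. Put $G=(\int\la y\ra^{N_0}G_y^q\,dy)^{1/q}$ with $N_0$ large, so that $\|G\|_{L^q(\Sigma)}\les1$.

Let $Q\subset\Sigma$ be measurable and $0<\epsilon<1/q'$. The Cauchy--Schwarz inequality in $\lambda$, H\"older's inequality in $h$ and $y$, and Lemma~\ref{lem:square} with $p=1/\epsilon$ give
\begin{equation}\label{eq:Qbound}
\begin{aligned}
\int_Q|(M_h^{hi}g)(\sigma_hx)|\,dh&\leq\int\!\!\int_QG_y(h)\,(\mS_yg)(\sigma_hx)\,dh\,dy\\
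&\les_\epsilon|Q|^{\frac1{q'}-\epsilon}\|G\|_{L^q(Q)}\|g\|_\infty.
\end{aligned}
\end{equation}
Taking $Q=\Sigma$ bounds $Z$, and hence $\Gamma(f)$, on $L^\infty$. Since $\Gamma(f)^*=-\Gamma(\overline f)$, we conclude that $\|\Gamma(f)\|_*\les1$.

Now let $B(Q)=\int_QS_hM_h^{hi}\,dh$, which commutes with $e^{itH_0}$. We have $(S_hM_h^{hi})^*=S_hM_h'$, where the symbol of $M_h'$ is obtained from that of $M_h^{hi}$ by complex conjugation and reflection in $\omega^\perp$. The reflected $\widetilde p_\omega$ obeys the same bounds as $\widetilde p_\omega$. So \eqref{eq:Qbound} also holds for $M_h'$, after enlarging $G$. Thus
\begin{equation}\label{eq:BQ}
\|B(Q)\|_*\les_\epsilon|Q|^{\frac1{q'}-\epsilon}\|G\|_{L^q(Q)},\qquad\|G\|_{L^q(\Sigma)}\les1.
\end{equation}

\smallskip\noindent\emph{Step 3: chaining.} Choose nested partitions $\mP_j$, $j\geq0$, of $\Sigma$ into cells of diameter $\les2^{-j}$ and measure $\approx2^{-nj}$. For each cell $Q$ pick $h\in Q$ and put $\phi_Q=\phi_h$. Let $Q^*$ be the parent of $Q$. Then
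$$
Z=\sum_{Q\in\mP_\ell}\phi_QB(Q)+Z_\ell,\qquad Z_\ell=\sum_{j>\ell}\sum_{Q\in\mP_j}(\phi_Q-\phi_{Q^*})B(Q).
$$
Applied to a Schwartz function, the series converges boundedly and pointwise, by dominated convergence in $h$. The first sum is of the kind allowed in \eqref{eq:claim}.

If $Q\in\mP_j$ and $\phi_Q(x)\neq\phi_{Q^*}(x)$, then $|x\cdot\omega-\tau|\les2^{-j}\la x\ra$ on all of $Q$. By \eqref{eq:slab},
$$
\sum_{Q\in\mP_j}|Q|\,|\phi_Q(x)-\phi_{Q^*}(x)|\les2^{-j}\qquad\text{for every }x.
$$
The two parts of Lemma~\ref{lem:cut} now give $\sum_{Q\in\mP_j}|Q|\,\|V(\phi_Q-\phi_{Q^*})\|_X^{q'}\les2^{-\delta j}\|V\|_{\mV}^{q'}$. By \eqref{eq:BQ} and H\"older's inequality,
$$
\sum_{Q\in\mP_j}\|V(\phi_Q-\phi_{Q^*})\|_X\|B(Q)\|_*\les2^{n\epsilon j}\,2^{-\delta j/q'}\|V\|_{\mV}.
$$
Choosing $\epsilon<\delta/(nq')$ and summing over $j>\ell$ proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
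Since $1\in\mA$, we have $\|V\|_X\les\|V\|_{\mV}$. If this norm is small, then $A=\sum_{J\geq0}K_V^JV$ converges in $\mX$ and solves $A=V(I+\Gamma(A))$. By Lemma~\ref{lem:ident}, $W_+=I+\Gamma(A)$, and $\|\Gamma(A)\|_*\les\|V\|_{\mV}$.
\end{proof}

\section{Low Energies and Embedded Eigenvalues}\label{sec:low}

In this section $V$ satisfies the hypotheses of Theorem~\ref{thm:main}. We prove the following statement, which is local in energy.

\begin{prop}\label{prop:low}
For every $\rho_0\geq0$ there is an open set $\mathcal N\supset\{|\xi|=\rho_0\}$ such that $W_+\eta(D)$ exists and is admissible for all $\eta\in C_c^\infty(\mathcal N)$.
\end{prop}

Let $\mR_0(z)=(H_0-z)^{-1}$, with boundary values $\mR_0^\pm(E)$ for $E\geq0$. We use three standard facts.
\begin{enumerate}[(R1)]
\item $\mR_0(z)$ and $\mR_0^\pm(E)$ are uniformly bounded from $L^{p_0}$ to $L^{p_0'}$.
\item For $F\in L^{p_0}$, the map $z\mapsto\mR_0(z)F\in L^{p_0'}_{loc}$ extends continuously to the closed upper half-plane, and to the closed lower half-plane.
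\item For $\zeta\in C_c^\infty$, $\zeta\mR_0^\pm(E):L^{p_0}\to H^m$ is bounded, uniformly for bounded $E$.
\end{enumerate}
For $m=1$, (R1) is the uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS}. For $m>1$, scale to $|z|=1$. Where $z$ and $|\xi|$ are both near $1$, the symbol is a smooth multiple of $(|\xi|^2-z^{1/m})^{-1}$, and the case $m=1$ applies together with Bernstein's inequality. The rest is a symbol of order $-2m$, to which Sobolev's inequality applies. Fact (R2) follows from the kernel of $\mR_0(z)$ when $F\in C_c^\infty$, and in general from (R1). Fact (R3) follows from (R1) by writing $u=\mR_0^\pm(E)F$ as $(H_0+1)^{-1}(F+(E+1)u)$. By (R1), (R3) and approximation of $V$, the operators $V\mR_0^\pm(E)$ are compact on $L^{p_0}$.

The next lemma is a version of Agmon's decay theorem \cite{Ag}; compare \cite{IS}.

\begin{lemma}\label{lem:eigen}
Let $E>0$. For either sign,
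$$
\ker(H-E)=\{u\in L^{p_0'}:u=-\mR_0^\pm(E)Vu\}.
$$
This space is finite-dimensional and contained in $L^1$.
\end{lemma}

\begin{proof}
If $Hu=Eu$, then $\mR_0(E\pm i\epsilon)Vu=-\mR_0(E\pm i\epsilon)(H_0-E)u\to-u$ in $L^2$. This gives one inclusion. The right side is finite-dimensional by compactness.

Conversely, let $u=-\mR_0^\pm(E)F$ with $F=Vu$, for one choice of sign. Then $\la\mR_0^\pm(E)F,F\ra=-\la u,Vu\ra$ is real. So the nonnegative form defined by $-i(\mR_0^+(E)-\mR_0^-(E))$ vanishes at $F$. By the Cauchy--Schwarz inequality, $u=-\mR_0^+(E)F=-\mR_0^-(E)F$.

Write $1=\eta_0+\sum_{j\geq1}\eta_j$, a finite sum, where $\eta_0$ vanishes near the sphere $|\xi|^{2m}=E$. Each $\eta_j$ with $j\geq1$ lies in $C_c^\infty(\R^n\setminus\{0\})$ and is supported in a cone $\xi\cdot e_j\geq\frac34|\xi|$, $|e_j|=1$. The convolution kernel of $\mR_0^\pm(E)\eta_0(D)$ decays rapidly for $|x|\geq1$. For $j\geq1$, the kernel of $\mR_0^\pm(E)\eta_j(D)$ is
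$$
\pm i(2\pi)^{-n}\int_0^\infty\!\!\int e^{ix\cdot\xi\mp it(|\xi|^{2m}-E)}\eta_j(\xi)\,d\xi\,dt.
$$
It decays rapidly in the region $\pm x\cdot e_j\leq|x|/2$, where the gradient of the phase is $\gtrsim|x|+t$.

We estimate $\eta_j(D)u(x)$ for $|x|>R\geq4$, choosing the sign so that $\pm x\cdot e_j\leq0$. By the kernel bounds, the part of $F$ supported in $|x|\leq R/4$ contributes $O(|x|^{-N})$ for every $N$. The rest of $F$ is handled by (R1). Hence $\mathfrak m(R)=\|u\|_{L^{p_0'}(|x|>R)}$ satisfies
$$
\mathfrak m(R)\leq C\|V\|_{L^{n/2m}(|x|>R/4)}\,\mathfrak m(R/4)+C_NR^{-N}.
$$
The coefficient of $\mathfrak m(R/4)$ tends to zero, so iteration gives $\mathfrak m(R)=O(R^{-N})$ for all $N$. Thus $u\in L^1\cap L^2$. Since $H_0u=Eu-Vu\in H^{-m}$, we have $u\in H^m$ and $Hu=Eu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Put $E_0=\rho_0^{2m}$.

\smallskip\noindent\emph{Step 1: removing the eigenvalue.} Let $\{\psi_j\}$ be a basis of $\ker(H-E_0)$. It is finite, and it is empty if $E_0=0$. Choose $\alpha_j\in C_c^\infty$ with $\la\alpha_j,\psi_i\ra=\delta_{ij}$, and put
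$$
\tV=V+\sum_j\la\,\cdot\,,\psi_j\ra\alpha_j.
$$
We claim that $I+\tV\mR_0^-(E_0)$ is injective on $L^{p_0}$. Let $F$ lie in its kernel and put $u=-\mR_0^-(E_0)F$, so that $F=\tV u$. If $E_0=0$, then $u\in\dot H^m$ and $Hu=0$, so $u=0$. If $E_0>0$, Lemma~\ref{lem:eigen} gives
$$
\la Vu,\psi_i\ra+\la u,\psi_i\ra=\la F,\psi_i\ra=-\la F,\mR_0^+(E_0)V\psi_i\ra=\la u,V\psi_i\ra.
$$
So $\la u,\psi_i\ra=0$ for all $i$, and $F=Vu$. By Lemma~\ref{lem:eigen} again, $u$ lies in the span of the $\psi_i$, and hence $u=0$. In both cases $F=0$.

\smallskip\noindent\emph{Step 2: reduction to finite rank.} Fix a radial $\Theta\in C_c^\infty$ equal to $1$ for $|\xi|\leq\rho_0+2$. The operator $\Theta(D)$ commutes with $\mC$, so $\mX_\Theta=\{A\in\mX:A\Theta(D)=A\}$ is a closed submodule. We claim that
\begin{equation}\label{eq:rank}
\tV=U+\sum_j\la\,\cdot\,,b_j\ra a_j,\qquad a_j\in C_c^\infty,\quad b_j\in L^1\cap L^2,
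\end{equation}
where the sum is finite and $K_UA:=U\Gamma(A)$ satisfies
\begin{equation}\label{eq:Usmall}
\|K_U\|_{\mX_\Theta\to\mX_\Theta}\leq\tfrac12,\qquad\sup_{0\leq\rho\leq\rho_0+2}\|U\mR_0^-(\rho^{2m})\|_{L^{p_0}\to L^{p_0}}\leq\tfrac12.
\end{equation}

Write $V=V_1+V_2$ with $V_1\in C_c^\infty$ and $\|V_2\|_{\mV}$ small. Then $V_2$ contributes little to both norms. Let $\Pi_\delta$ be convolution with a $C_c^\infty$ approximate identity, and put $T_\delta A=(I-\Pi_\delta)A\Theta(D)$. These operators are uniformly bounded on $\mX$, because $\Pi_\delta$ is an average of translations. For $f\in C_c^\infty$, the element
$$
e^{-iy\cdot D}f\Theta(D)=f(\cdot-y)\,e^{-iy\cdot D}\Theta(D)
$$
of $\mX$ depends continuously on $y$, so $T_\delta f\to0$ as $\delta\to0$. By Proposition~\ref{prop:Born} and (R3), $(I-\Pi_\delta)V_1$ contributes little to both norms when $\delta$ is small.

The integral kernel of $\Pi_\delta V_1$ lies in $C_c^\infty(\R^{2n})$. It can therefore be approximated in that space by finite sums $\sum a_j(x)\overline{b_j(z)}$ with $a_j,b_j\in C_c^\infty$. An operator with a Schwartz kernel $k(x,z)$ can be written as
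\begin{equation}\label{eq:kernel}
\int k(x,x-y)\,e^{-iy\cdot D}\,dy.
\end{equation}
By \eqref{eq:module}, Proposition~\ref{prop:Born} and (R1), it contributes at most $C\int\|k(\cdot,\cdot-y)\|_{\mV}\,dy$ to either norm. So the approximation error also contributes little. Including the pairs $(\alpha_j,\psi_j)$ among the $(a_j,b_j)$ proves the claim.

\smallskip\noindent\emph{Step 3: a matrix in the Wiener algebra.} For $\beta\in\mF L^1$ supported in $|\xi|\leq\rho_0+2$ and $a\in C_c^\infty$, define
$$
(a\otimes\beta)g=a\,(2\pi)^{-n}\int\beta(\xi)\widehat g(\xi)\,d\xi.
$$
By \eqref{eq:kernel}, $a\otimes\Theta\in\mX$, and so $a\otimes\beta=(a\otimes\Theta)\beta(D)\in\mX_\Theta$. For admissible $Z$ let $[Z]_i=\overline{\mF(Z^*b_i)}\in\mF L^1$. Then
$$
\la Zg,b_i\ra=(2\pi)^{-n}\int[Z]_i\,\widehat g\,d\xi,\qquad[Z\beta(D)]_i=[Z]_i\,\beta.
$$
Let $\mG=(I-K_U)^{-1}$ on $\mX_\Theta$; it commutes with right multiplication by $\mC$. Fix $\theta\in C_c^\infty(\{|\xi|<\rho_0+2\})$ equal to $1$ for $|\xi|\leq\rho_0+1$, and put
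$$
\Phi_{ij}=\big[\Gamma\big(\mG(a_j\otimes\theta)\big)\big]_i\in\mF L^1.
$$

To compute $\Phi$, suppose that $A\in\mX_\Theta$ has the form $Ag=\int F(\xi)\widehat g(\xi)\,d\xi$, with $F:\R^n\to L^{p_0}$ continuous and compactly supported. By \eqref{eq:Abel}, (R1) and (R2),
$$
\Gamma(A)g=-\int\mR_0^-(|\xi|^{2m})F(\xi)\,\widehat g(\xi)\,d\xi.
$$
Thus $K_UA$ has the same form, with $F$ replaced by $-U\mR_0^-(|\xi|^{2m})F$. This function is again continuous, by (R1) and (R2). Summing both Neumann series with the help of \eqref{eq:Usmall}, we obtain
$$
\Phi_{ij}(\xi)=-\big\la\mR_0^-(E)\big(I+U\mR_0^-(E)\big)^{-1}a_j,b_i\big\ra,\qquad E=|\xi|^{2m},\quad|\xi|\leq\rho_0+1.
$$
Suppose $|\xi|=\rho_0$ and $\Phi(\xi)c=c$ for a vector $c$. Put $F=(I+U\mR_0^-(E_0))^{-1}\sum c_ja_j$. Then $c_i=-\la\mR_0^-(E_0)F,b_i\ra$, and \eqref{eq:rank} gives $F+\tV\mR_0^-(E_0)F=0$. By Step 1, $F=0$ and so $c=0$. Hence $\det(I-\Phi)\neq0$ on an open set $\mathcal N\subset\{|\xi|<\rho_0+1\}$ that contains $\{|\xi|=\rho_0\}$.

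\smallskip\noindent\emph{Step 4: solving the equation.} Let $\eta\in C_c^\infty(\mathcal N)$. Then $\tV\theta(D)\in\mX_\Theta$, and
$$
\gamma_i:=\big[\Gamma\big(\mG(\tV\eta(D))\big)\big]_i=\big[\Gamma\big(\mG(\tV\theta(D))\big)\big]_i\,\eta
$$
belongs to $\mF L^1$ and vanishes outside $\operatorname{supp}\eta$. Wiener's lemma states that if an element of $1+\mF L^1$ has no zero on a compact set, then its reciprocal agrees on that set with an element of $\mF L^1$. By this and Cramer's rule, $(I-\Phi)\beta=\gamma$ has a solution with entries in $\mF L^1$, supported in $\operatorname{supp}\eta$. Put
$$
A=\mG\Big(\tV\eta(D)+\sum_ja_j\otimes\beta_j\Big),\qquad Z=\eta(D)+\Gamma(A).
$$
Then $Z$ is admissible, and $[\Gamma(A)]_i=\gamma_i+\sum_j\Phi_{ij}\beta_j=\beta_i$. Therefore
$$
A=U\Gamma(A)+\tV\eta(D)+\sum_ja_j\otimes[\Gamma(A)]_j=\tV Z.
$$
As in Lemma~\ref{lem:ident}, for $g\in H^{2m}$ we get $Zg\in H^m$ and $(H_0+\tV)Zg=ZH_0g$. Pairing with $\psi_i$ gives $(E_0+1)\la Zg,\psi_i\ra=\la ZH_0g,\psi_i\ra$. Since $H_0$ has no eigenvalues, $Z^*\psi_i=0$. Hence $A=\tV Z=VZ$, and Lemma~\ref{lem:ident} gives $W_+\eta(D)=Z$.
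\end{proof}

\section{High Energy}\label{sec:high}

Let $P_\Lambda=\tchi(|D|/\Lambda)$. These operators are uniformly bounded in $\mC$ and commute with $\mC$.

\begin{prop}\label{prop:high}
Let $V\in\mV$ be real-valued. For $\Lambda$ sufficiently large, $W_+P_{2\Lambda}$ exists and is admissible.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:RL}
\|V\Gamma(f)P_\Lambda\|_{\mX}\to0\quad\text{as }\Lambda\to\infty,\qquad f\in C_c^\infty.
\end{equation}
By Proposition~\ref{prop:Born} we may assume $V\in C_c^\infty$. If $m>1$, the symbol of $M_h$ in \eqref{eq:refl} lies in $\mF L^1$, so $\|M_hP_\Lambda\|_*\to0$ for each $h$. Then \eqref{eq:RL} follows from Lemmas~\ref{lem:formula} and \ref{lem:cut} by dominated convergence.

If $m=1$, then $M_h=L(\tau,\omega)$ is a scalar, and all $\tau$-derivatives of $L$ are $O(\la\tau\ra^{-2})$ because $n\geq3$. Hence $\|V(x)L(x\cdot\omega+t,\omega)\|_X\les\la t\ra^{-2}$. Substituting $y=-2t\omega$ in \eqref{eq:transl} gives
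$$
V\Gamma(f)=\int v(y)e^{-iy\cdot D}\,dy,\qquad v\in L^1(\R^n;X).
$$
Right multiplication by $P_\Lambda$ replaces $v$ with $v-v*k_\Lambda$, where $k_\Lambda$ is the convolution kernel of $\chi(|D|/\Lambda)$. Since $k_\Lambda$ is an approximate identity, \eqref{eq:RL} follows.

Apply the last part of Proposition~\ref{prop:Born} to $T_\Lambda A=(K_VA)P_\Lambda$. For large $\Lambda$ we find that $K_V^2$ has norm at most $\frac12$ on the closed invariant subspace $\{A\in\mX:AP_\Lambda=A\}$. This subspace contains $VP_{2\Lambda}$. So $A=\sum_{J\geq0}K_V^J(VP_{2\Lambda})$ converges in $\mX$ and solves $A=V(P_{2\Lambda}+\Gamma(A))$. Lemma~\ref{lem:ident} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\Lambda$ as in Proposition~\ref{prop:high}. By compactness, $\chi(|\xi|/2\Lambda)$ is a finite sum of functions $\eta$ to which Proposition~\ref{prop:low} applies. Hence $W_+$ exists and is admissible.

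For completeness, write $V=vw$ with $v=|V|^{1/2}$. The operator $w\mR_0(z)v$ is compact on $L^2$ and norm continuous up to the real axis from either side. For bounded, compactly supported $V$ this is seen from the kernel, and in general it follows from (R1). By Lemma~\ref{lem:eigen}, $I+w\mR_0^\pm(E)v$ fails to be invertible at $E>0$ exactly when $E$ is an eigenvalue. The positive eigenvalues therefore form a countable, relatively closed subset of $(0,\infty)$. On each compact interval in its complement, $v$ and $w$ are both $H_0$-smooth and $H$-smooth, by the resolvent identity. The Kato--Lavine theorem \cite[Theorem XIII.31]{RS} shows that the range of $W_\pm$ contains the spectral subspace of $H$ for the interior of each such interval. The negative spectrum is discrete, so $W_\pm W_\pm^*=P_{ac}(H)$.
\end{proof}

\section{Sharpness of the Decay}\label{sec:sharp}

We prove Theorem~\ref{thm:sharp}. In both examples $\|V\|_{n/2m}$ is small. Zero energy is then regular by Sobolev's inequality. The wave operators are unitary by (R1) and Kato's theorem on small smooth perturbations \cite[Theorem XIII.26]{RS}.

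\begin{proof}[Proof of i)]
Suppose $W_+$ is admissible, and let $f$ be the indicator function of the ball $|x|<R$. The kernel of $\mR_0(-\epsilon)$ is $O(|x|^{2m-n})$ uniformly in $\epsilon>0$. Hence
$$
\|(H+\epsilon)^{-1}f\|_\infty=\|W_+\mR_0(-\epsilon)W_+^*f\|_\infty\les\|f\|_1^{\frac{2m}n}\|f\|_\infty^{1-\frac{2m}n}\approx R^{2m}.
$$
Let $G_0=\mR_0(0)$, whose kernel is a positive multiple of $|x-y|^{2m-n}$. By (R1) and (R2), $(H+\epsilon)^{-1}f\to\sum_{j\geq0}(G_0|V|)^jG_0f$ in $L^{p_0'}_{loc}$ as $\epsilon\to0$. All terms are nonnegative, and $G_0f\gtrsim R^{2m}$ on $|x|<R$. For $|x|\leq1$, the term $j=1$ is therefore
$$
\gtrsim R^{2m}\int_{2<|z|<R}|V(z)|\,|z|^{2m-n}\,dz\approx R^{2m}\log\log R.
$$
This is a contradiction for large $R$.
\end{proof}

\begin{proof}[Proof of ii)]
We use oscillating shells, as in \cite{GV,EGG1}. Let $L^{2,\sigma}=\la x\ra^{-\sigma}L^2$. By the limiting absorption principle \cite{Ag}, $\mR_0^+(\rho^{2m}):L^{2,1}\to L^{2,-1}$ is bounded and continuous for $1\leq\rho\leq2$. The same holds, uniformly, for the resolvent $\mR_V^+$ of $H$ when $\|\la x\ra^2V\|_\infty$ is small, as it will be for all potentials below. Fix a real radial $a\in C_c^\infty$ with $\widehat a\neq0$ on the unit sphere, and put
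$$
e_V(\rho)=\operatorname{Im}\la\mR_V^+(\rho^{2m})a,a\ra.
$$
The resolvent identity gives $|e_V-e_{V'}|\les\|\la x\ra^2(V-V')\|_\infty$. Let $\Delta_R$ denote the $n$-th forward difference in $\rho$ at $\rho=1$, with step $1/R$.

If $W_+$ is bounded on $L^\infty$, then $g=W_+^*a\in L^1$. Comparing spectral densities gives
$$
e_V(\rho)=C\rho^{n-2m}\iint\widehat{d\omega}(\rho(x-y))\,g(x)\overline{g(y)}\,dx\,dy,
$$
where $d\omega$ is surface measure on $S^{n-1}$. Since $|\partial_\rho^j\,\widehat{d\omega}(\rho z)|\les\la z\ra^{j-\frac{n-1}2}$, it follows that
\begin{equation}\label{eq:nec}
|\Delta_Re_V|\les R^{-\frac{n-1}2}\qquad\text{for all large }R.
\end{equation}

Let $V_0\in C_c^\infty$ be real, radial and small, and let $u_\rho=\mR_{V_0}^+(\rho^{2m})a$. Then $u_\rho=\mR_0^+(\rho^{2m})F_\rho$, where $F_\rho=a-V_0u_\rho$ is radial, has fixed compact support, is smooth in $\rho$, and is close to $a$ in $L^{2,1}$. So $e_{V_0}$ is smooth, and the asymptotics of the free kernel give
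$$
u_\rho(x)=|x|^{-\frac{n-1}2}e^{i\rho|x|}\big(b(\rho)+O(|x|^{-1})\big).
$$
Here $b$ is smooth, and $b(1)$ is a nonzero multiple of the value of $\widehat{F_1}$ on the unit sphere. By the trace theorem, $b(1)\neq0$. For $R\leq|x|\leq2R$ we have
$$
\Delta_R[u_\rho(x)^2]=|x|^{1-n}\big(w_R(x)+O(R^{-1})\big),\qquad w_R=b(1)^2e^{2i|x|}(e^{2i|x|/R}-1)^n.
$$
Fix a nonzero $\zeta\in C_c^\infty(1,2)$ with $\zeta\geq0$, and put $U_R=R^{-\beta}\zeta(|x|/R)\,|b(1)|^{-2}\operatorname{Im}w_R$. Then $|\partial^\alpha U_R|\les_\alpha R^{-\beta}$, with constants independent of $V_0$. Also $\|U_Ru_\rho\|_{L^{2,1}}^2=O(R^{3-2\beta})$. The resolvent identity gives
$$
e_{V_0+U_R}(\rho)=e_{V_0}(\rho)-\operatorname{Im}\int U_Ru_\rho^2\,dx+O(R^{3-2\beta}).
$$
We have $\Delta_Re_{V_0}=O(R^{-n})$ and $\beta>2$. So for large $R$ the middle term dominates, and
$$
|\Delta_Re_{V_0+U_R}|\geq c(V_0)R^{1-\beta},\qquad c(V_0)>0.
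$$

Note that $1-\beta>-\frac{n-1}2$. Starting from $V^{(0)}=0$, we can therefore define $V^{(j)}=V^{(j-1)}+U_{R_j}$ so that $|\Delta_{R_j}e_{V^{(j)}}|\geq jR_j^{-(n-1)/2}$. We take $R_1$ large, and $R_{j+1}>2R_j$ so large that $R_{j+1}^{2-\beta}\leq R_j^{-(n-1)/2}$. The limit $V$ satisfies the required derivative bounds. It is small in both norms used above, because $\beta>2m$. Finally $|e_V-e_{V^{(j)}}|\les R_{j+1}^{2-\beta}$, so \eqref{eq:nec} fails for $V$.
\end{proof}

\section{Proofs of the Technical Lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
The statements are invariant under translations and dilations. So we may assume that $V$ is a unit atom, and for the compactness assertion that it is also smooth. Note that $q\leq\frac{n-1}{n-2}\leq\min(\nu,\nu')$. In what follows $f$ is supported in the unit ball, so $f^\sharp$ is supported in $|\tau|\leq1$, and H\"older's inequality lets us lower exponents in $\tau$ and $\omega$.

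If $n\leq4m-1$, then $1<\nu\leq2$, and
\begin{equation}\label{eq:Y1}
\|f\|_Y\les\|f\|_\nu.
\end{equation}
This is a standard bound for the Radon transform, cf.\ \cite{Str}. To see it, consider the analytic family $g\mapsto(|D|^zg)^\sharp=|D_\tau|^zg^\sharp$. For $\operatorname{Re}z=0$ it maps the Hardy space to $L^1(\R\times S^{n-1})$, with polynomial growth in $z$. For $\operatorname{Re}z=\frac{n-1}2$ it maps $L^2$ to $L^2$, by Plancherel's theorem. By interpolation \cite{FS} it maps $L^\nu$ to $L^\nu$ for $z=\frac{n-1}{\nu'}=n-2m$. The boundedness of the Hilbert transform then gives \eqref{eq:Y1}.

If $n>4m-1$, then $1<\nu'<2$. The Hausdorff--Young inequality in $\tau$ and the identity $(n-2m)\nu'=n-1$ give
\begin{equation}\label{eq:Y2}
\|f\|_Y\les\|\widehat f\|_{\nu'}.
\end{equation}

In all dimensions, Plancherel's theorem in $\tau$ gives
\begin{equation}\label{eq:Y3}
\|f\|_Y\les\|f\|_{Y_s},\qquad\|g\|_{Y_\gamma}:=\big\|r^{\gamma+\frac{n-1}2}\widehat g(r\omega)\big\|_{L^q(S^{n-1};L^2(0,\infty))}.
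\end{equation}
Let $\gamma_1=\frac{n-2}2$, so that $s<\gamma_1$. We claim that, for $0\leq\gamma\leq\gamma_1$, any unit vector $e$, and any bounded function $\phi$ of $x\cdot e$,
\begin{equation}\label{eq:ridge}
\|g\phi\|_{Y_\gamma}\les\|\phi\|_\infty\|g\|_{H^\gamma},\qquad g\in H^\gamma.
\end{equation}
Let $\xi_\perp$ denote the component of $\xi$ orthogonal to $e$. We have $\frac1q=\frac12+\frac{n-1}{2n}$. Also $|\omega_\perp|^{-\gamma}\in L^{\frac{2n}{n-1}}(S^{n-1})$, because $\frac{2n}{n-1}\gamma_1<n-1$. H\"older's inequality on the sphere therefore gives
$$
\|g\phi\|_{Y_\gamma}\les\big\||D_\perp|^\gamma(g\phi)\big\|_2=\big\|\phi\,|D_\perp|^\gamma g\big\|_2.
$$
This proves \eqref{eq:ridge}.

The bound in i) follows from \eqref{eq:Y1} for $L^\nu$ atoms, and from \eqref{eq:Y3} and \eqref{eq:ridge} for $H^s$ atoms. For the remaining atoms it follows from \eqref{eq:Y2}, since on the Fourier side $\phi$ acts by a translation or by a directional Riesz projection. If $V$ is smooth, the functions $V\phi$ are bounded in $Y_{\gamma_1}$ by \eqref{eq:ridge}. Their Fourier transforms are uniformly bounded and equicontinuous. Since $s<\gamma_1$, they form a relatively compact set in $Y_s$, and hence in $X$.

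For ii), note that $|\phi_j|\in\{0,1\}$, so
$$
\sum_jw_j\|g\phi_j\|_p^p\leq d\,\|g\|_p^p,\qquad1\leq p<\infty.
$$
With $p=\nu$ and \eqref{eq:Y1}, this settles the case $n\leq4m-1$. With $p=2$, it shows that the map $g\mapsto(g\phi_j)_j$ has norm at most $d^{1/2}$ from $L^2$ to $\ell^2(w;L^2)$. We have $L^2=\mF L^2\subset Y_0$. The same map is bounded, uniformly in the family, from $H^{\gamma_1}$ to $\ell^2(w;Y_{\gamma_1})$, and from $\mF L^p$ to $\ell^2(w;\mF L^p)$ for any fixed $1<p<\nu'$. When $n>4m-1$, complex interpolation \cite{BL} shows that it has norm $\les d^\delta$, for some $\delta>0$, from $H^s$ to $\ell^2(w;Y_s)$ and from $\mF L^{\nu'}$ to $\ell^2(w;\mF L^{\nu'})$. Now use \eqref{eq:Y2}, \eqref{eq:Y3} and $\sum w_j\leq1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:square}]
For every unit cube $Q\subset\R^n$ and $1<p<\infty$,
\begin{equation}\label{eq:cube}
\|\mS_yg\|_{L^p(Q)}\les_p\la y\ra^C\|g\|_\infty.
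\end{equation}
For the part of $g$ supported in $3Q$ this is the Littlewood--Paley inequality. For the rest of $g$, the term of index $\lambda$ is pointwise $\les\la y\ra^C\lambda^{-1}\|g\|_\infty$ on $Q$, which is summable over $\lambda\geq\frac1{16}$.

Normalize so that the right side of \eqref{eq:cube} is $1$, write $u=\mS_yg$, and fix $x$. Put $z=\sigma_hx=x+t\omega$, where $t=2(\tau-x\cdot\omega)$. The map $h\mapsto z$ is two-to-one, with $dz=2|z-x|^{n-1}dh$. The region $|t|<1$ contributes
$$
\les\int_{|z-x|<1}u(z)^p\,|z-x|^{1-n}\,dz\les1,
$$
by H\"older's inequality and \eqref{eq:cube} with exponent $(n+1)p$.

For dyadic $T\geq1$, let $\Sigma_T=\{h\in\Sigma:T\leq|t|<2T\}$. This set is empty unless $T\les\la x\ra$, and $|\Sigma_T|\les T/\la x\ra$ by \eqref{eq:slab}. Its image lies in the set where $|z-x|\leq2T$ and $\big||z|-|x|\big|\leq4$, which is covered by $O(T^{n-1})$ unit cubes. So $\int_{\Sigma_T}u(\sigma_hx)^{2p}\,dh\les1$ by \eqref{eq:cube}. By the Cauchy--Schwarz inequality,
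$$
\int_{\Sigma_T}u(\sigma_hx)^p\,dh\les(T/\la x\ra)^{1/2}.
$$
Summing over $T\les\la x\ra$ completes the proof.
\end{proof}

\end{document}
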